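\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\an}[1]{\langle #1 \rangle}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\UI}{U^{\mathrm{I}}}
\newcommand{\UII}{U^{\mathrm{II}}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
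\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Full-dimensional invariant tori for the Benjamin-Bona-Mahony equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on every circle of transcendental radius, the Benjamin-Bona-Mahony (BBM) equation has small analytic invariant tori with one independent frequency for each Fourier mode. No external parameter is used. The twist condition is computed at the zero solution only, and is carried along the construction by a boundary uniqueness theorem.
\end{abstract}

\section{Introduction}

The solutions of a linear dispersive equation on a circle move on invariant tori. For a typical initial datum the torus has full dimension, in the sense that every Fourier mode is excited. A basic question about Hamiltonian PDEs is whether such tori still exist in the presence of a nonlinearity. We study it for the Benjamin-Bona-Mahony equation \cite{BBM}
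\begin{equation}\label{BBM}
\partial_t u-\partial_t\partial_x^2u+\partial_xu+\partial_x(u^2)=0\qquad\textrm{on } L\T=\R/2\pi L\Z ,
\end{equation}
where $u$ is real and has zero mean. This equation has only three local conservation laws \cite{Olver}. It contains no potential that could be tuned, and its linear frequencies accumulate at $0$.

Finite-dimensional invariant tori for PDEs go back to Kuksin \cite{Kuksin} and Wayne \cite{Wayne}, and to Kuksin and P\"oschel \cite{KP} for equations without parameters. Infinite-dimensional tori were first obtained with a potential providing infinitely many parameters, by Bourgain \cite{B96,B05} and by P\"oschel \cite{P02}, who excites the modes one after the other. Without parameters, the frequencies have to be moved by the amplitudes. One then needs the Jacobian matrix of the amplitude-to-frequency map, called the twist matrix, to remain invertible as the number of modes grows. Berti and Biasco \cite{BB} performed finitely many steps of this construction.

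The infinite construction is recent. Bernier, Gr\'ebert and Robert \cite{BGR} obtained infinite-dimensional tori for Schr\"odinger equations, built on a sparse set of modes. Sparse tori were then found by Wu and Yuan \cite{WY} for a perturbed modified KdV equation and by Huang \cite{Huang} for generalized Benjamin-Ono equations. Bernier and Procesi \cite{BP} reached full dimension for Schr\"odinger equations, by means of sharp estimates on the twist matrix that are uniform in the number of modes.

For BBM, Yuan \cite{Yuan} constructed finite-dimensional tori when $L$ is transcendental; see \cite{SY} for a variant of the equation. To our knowledge, no infinite-dimensional torus was known, even a sparse one. An obstacle is that the twist matrix of BBM is far from diagonal: its $i$-th row contains of the order of $i$ entries as large as the diagonal one, see \eqref{twist0}.

Our starting point comes from another topic, discrete wave turbulence. De Suzzoni \cite{dS} showed that, if one avoids certain algebraic values of $L$, only the trivial resonances of BBM remain, and that their sole effect is to turn the phase of each mode at a speed given by an explicit rational kernel. This kernel gives the twist matrix at the zero solution. When $L$ is transcendental, the arithmetic argument that removes the resonances also prevents the determinants built from the kernel from vanishing. Here, we prove that this purely qualitative information passes from each torus to the next one, and we deduce the existence of full-dimensional tori.

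\subsection{Framework and result}

Set $W=(1-\partial_x^2)^{-1}\partial_x$, so that \eqref{BBM} reads $\partial_tu+W(u+u^2)=0$. The operator $W$ multiplies $e^{\ii jx/L}$ by $\ii\varpi_j$, where
\[
\varpi_j=\frac{Lj}{L^2+j^2}.
\]
Let $H$ be the space of real functions $v=\sum_{j\neq0}v_je^{\ii jx/L}$ such that $\|v\|_H^2=\sum|v_j|^2/|\varpi_j|$ is finite. This is the zero mean part of $H^{1/2}(L\T)$. It carries the symplectic form of the equation,
\[
\mathcal W(v,w)=\frac1{2\pi L}\int_{L\T}v\,W^{-1}w\,dx .
\]
We write $\mathcal Z$ for the set of finitely supported integer sequences $k=(k_j)_{j\geq1}$ and $(e_j)_{j\geq1}$ for its canonical basis. We set $\pi(k)=\sum jk_j$ and $\an k=\sum j|k_j|$. The torus $\T^{\N^*}$ has the product topology.

\begin{theorem}\label{th:main}
Let $L>0$ be transcendental and let $a,\varepsilon>0$. There exist $\omega\in\R^{\N^*}$ and real numbers $(\hat u_k)_{k\in\mathcal Z}$, even in $k$ and null when $\pi(k)=0$, with $\sum_k|\hat u_k|e^{a\an k}\leq\varepsilon$, such that
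\[
\mathcal U(\theta)(x)=\sum_{k\in\mathcal Z}\hat u_k\,e^{\ii(k\cdot\theta+\pi(k)x/L)},\qquad\theta\in\T^{\N^*},
\]
has the following properties.
\begin{enumerate}
\item For all $\theta$, the function $u(t)=\mathcal U(\theta-t\omega)$ solves \eqref{BBM}.
\item The $\omega_j$ are rationally independent. For all $j\geq1$, we have $|\omega_j-\varpi_j|\leq\varepsilon/j$ and $\hat u_{e_j}>0$. The map $\mathcal U$ is a homeomorphism from $\T^{\N^*}$ onto its image in $H$.
\item For all $\theta$, the closed span of the vectors $\partial_{\theta_j}\mathcal U(\theta)$, $j\geq1$, is a Lagrangian subspace of $H$: it is equal to its orthogonal for $\mathcal W$.
\item The solutions of the equation linearised at $u$ satisfy $\|v(t)\|_H\leq2(1+|t|)\|v(0)\|_H$ for all $t\in\R$.
\end{enumerate}
\end{theorem}

The Bohr spectrum of $u$ contains all the $\omega_j$, so it does not lie in a finitely generated group. This gives the following.

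\begin{corollary}
If $L$ is transcendental, for instance if the spatial period is $1$, then BBM has arbitrarily small solutions that are analytic in space and almost periodic, but not quasi-periodic, in time.
\end{corollary}

\begin{remark}
The assumption on $L$ is the one under which \cite{Yuan} obtains finite-dimensional tori. We use it only in Proposition \ref{prop:origin}. We do not treat algebraic values of $L$.
\end{remark}

\begin{remark}
The idea of expressing full dimension by a Lagrangian property is from \cite{BP}, where it is proved for the whole tangent cone. Item 3 concerns the span of the angular derivatives. As in \cite{P02,BGR,BP}, each amplitude is chosen very small with respect to the previous ones. We have no lower bound on the amplitudes, and the theorem says nothing about typical initial data.
\end{remark}

We now describe the strategy. Following \cite{P02}, we add the modes one at a time. We never estimate the inverse of the twist matrix. We propagate instead the property that \emph{a polynomial in the frequencies and the twist coefficients which does not vanish at the zero solution does not vanish at the current torus}. To add a mode, we move the excited frequencies along a fixed direction, as in \cite{Eliasson,BB}, but with a complex parameter $\lambda$. Because the frequencies accumulate at $0$, the resonances that obstruct the construction stay close to the real axis. The new tori therefore depend holomorphically on $\lambda$ in a domain whose boundary contains the old torus and a real set of positive measure. By the Riesz-Privalov theorem, a quantity that does not vanish at the old torus vanishes almost nowhere on this set. The twist coefficients have further singularities along some curves, which we cross by the same theorem. Quasi-analyticity of KAM curves with respect to a complex frequency was proved by Carminati, Marmi and Sauzin \cite{CMS}. We do not know of an earlier use of it to propagate a twist condition.

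In Section \ref{sec:tori}, we define the finite-dimensional tori and their twist, and we study the zero solution. In Section \ref{sec:newton}, we add a mode by a Newton scheme that needs no twist condition. In Section \ref{sec:propag}, we propagate the non-degeneracy, and in Section \ref{sec:proof} we pass to the limit.

\subsection{Notations}

\begin{notation}[Integer vectors]
We set $\Z^*=\Z\setminus\{0\}$ and $e_{-j}=-e_j$, and we see $\Z^n$ as a subset of $\mathcal Z$. For $\ell\in\mathcal Z$, we set
\[
|\ell|=\sum_j|\ell_j|,\qquad|\ell|_{>n}=\sum_{j>n}|\ell_j|,\qquad|\ell|_*=\sum_jj^{-2}|\ell_j| .
\]
Once the number $n$ of excited modes is fixed, we write $\ell=\kappa+\ell'$ with $\kappa\in\Z^n$ and $\ell'$ supported in $(n,\infty)$. We call $\ell'$ the normal part of $\ell$.
\end{notation}

\begin{notation}[Small divisors]
Sequences of frequencies $\Omega=(\Omega_j)_{j\geq1}$ are extended by $\Omega_{-j}=-\Omega_j$. We say that $\Omega$ is Diophantine on a set $\mathcal S\subset\mathcal Z$ if there exist $c,C>0$ such that $|\ell\cdot\Omega|\geq c\an\ell^{-C}$ for all $\ell\in\mathcal S$. For $n\geq0$ and $1\leq p\leq m$, we set
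\[
\mathcal M_n=\{\ell\neq0\;|\;\pi(\ell)=0,\ |\ell|_{>n}\leq2\},\qquad
\mathcal R_{p,m}=\{\ell\neq0\;|\;|\ell|_{>p}\leq3,\ |\ell|_{>m}\leq2\}.
\]
Note that $\kappa\neq0$ for all $\ell\in\mathcal M_n$.
\end{notation}

Constants may depend on $L$, on $a$, and on the torus to which a mode is being added.

\section{Reducible tori}\label{sec:tori}

\subsection{Series, vectors and matrices}

Let $n\geq0$ and $\xi\in\C^n$. We consider series $f=\sum_{k\in\Z^n}f_kz^k$ in commuting variables $z_{\pm1},\dots,z_{\pm n}$ subject to the relations
\[
z_jz_{-j}=\xi_j .
\]
Here $z^k$ is the product of the $z_j^{k_j}$ with $k_j>0$ and of the $z_{-j}^{-k_j}$ with $k_j<0$. One should think of $z_{\pm j}=\sqrt{\xi_j}e^{\pm\ii\theta_j}$, but the series still make sense when $\xi_j=0$. We write $[f]_0=f_0$.

Radii $\rho\in(0,\infty)^n$ are \emph{admissible} if $\rho_j^2>|\xi_j|$ for all $j$. We then set $\rho^{|k|}=\prod\rho_j^{|k_j|}$ and $\|f\|_\rho=\sum|f_k|\rho^{|k|}$, which is an algebra norm. The Banach space does not depend on $\xi$, and the product is a bounded bilinear map that depends holomorphically on $\xi$. We write $\partial_{\xi_j}(fg)$ for the derivative of this product, the coefficients of $f$ and $g$ being fixed. We also use the derivations $\partial_pz^k=k_pz^k$ and $\partial_\omega=\sum\omega_p\partial_p$, and the operator $\varpi z^k=\varpi_{\pi(k)}z^k$.

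A \emph{vector} is a series such that $f_k=0$ when $\pi(k)=0$. Its component $f^{(i)}$, $i\in\Z^*$, is the sum of its terms with $\pi(k)=i$. A \emph{matrix} is a family $(M_{ij})_{i,j\in\Z^*}$ of series $M_{ij}=\sum_{\pi(k)=i-j}M_j^kz^k$. It acts on vectors by $(Mf)^{(i)}=\sum_jM_{ij}f^{(j)}$. We set
\[
\|M\|_\rho=\sum_k\rho^{|k|}\sup_j|j|\,|M_j^k| .
\]
Since $|j|\geq1$, we have $\|MM'\|_\rho\leq\|M\|_\rho\|M'\|_\rho$ and $\|Mf\|_\rho\leq\|M\|_\rho\|f\|_\rho$. We adjoin the identity $1$ to this Banach algebra.

For vectors $U$ and $f$, let $\Lambda_U$ be the matrix of $v\mapsto\varpi(v+2Uv)$. Let $Df$ be the matrix with entries $\partial f^{(i)}/\partial z_j$ for $|j|\leq n$ and $0$ otherwise, where we differentiate the monomials $z^k$ as written above. Since $|j\varpi_{j+p}|\leq L(1+|p|)$, we have for $0<\sigma\leq1$,
\begin{equation}\label{loss}
\|\partial_pf\|_{e^{-\sigma}\rho}+\|\Lambda_f-\Lambda_0\|_{e^{-\sigma}\rho}+(\min_j\rho_j)\|Df\|_{e^{-\sigma}\rho}\leq C\sigma^{-1}\|f\|_\rho .
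\end{equation}
The bound on $\partial_p$ holds for matrices too.

The involution $z^k\mapsto z^{-k}$, combined for matrices with $(i,j)\mapsto(-i,-j)$, defines \emph{even} and \emph{odd} objects. Parities multiply, $\varpi$ and $\partial_p$ reverse the parity, and $D$ preserves it.

The \emph{weight} of a monomial $z^k$ is $k-e_{\pi(k)}$ in a vector, and $k-e_i+e_j$ in the entry $(i,j)$ of a matrix. Weights add under products and belong to $\mathcal M_n\cup\{0\}$. The vectors of weight $0$ are spanned by
\[
Y_p=z_p+z_{-p},\qquad Z_p=z_p-z_{-p},\qquad1\leq p\leq n .
\]
We write $\PP$ for the projection on them. Note that $(Df)Z_p=\partial_pf$.

\begin{definition}
A \emph{normal form} is a matrix $N=\Omega+B$ of finite norm, where $\Omega=\operatorname{diag}(\Omega_j)$ is odd and, for some $n\times n$ complex matrix $b$,
\[
B_{ij}=\sgn(i)\,b_{|i||j|}\,z_iz_{-j}\quad\textrm{if }|i|,|j|\leq n,\qquad B_{ij}=0\quad\textrm{otherwise.}
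\]
We always write $\omega=(\Omega_1,\dots,\Omega_n)$.
\end{definition}

The matrix $B$ is odd and of weight $0$. It satisfies $BZ_p=0$ and $B^2=0$. On vectors, respectively matrices, of weight $\ell$ we have
\begin{equation}\label{diag}
\partial_\omega-N=\ell\cdot\Omega-B,\qquad\partial_\omega-\ad_N=\ell\cdot\Omega-\ad_B ,
\end{equation}
where $\ad_NM=NM-MN$. Since $B^2=0$ and $\ad_B^3=0$, these operators are inverted by finite Neumann series as soon as $\ell\cdot\Omega\neq0$.

\begin{definition}
A \emph{torus of order $n$} is a quadruple $(\xi,U,\Phi,N)$, where $U$ is an even vector, $\Phi$ is an even invertible matrix, $N$ is a normal form, and $U$, $\Phi^{\pm1}-1$, $N$ have finite norm for some admissible radii. We require that
\begin{itemize}
\item[(T1)] $E:=\partial_\omega U-\varpi(U+U^2)=0$ and $R:=\partial_\omega\Phi+\Phi N-\Lambda_U\Phi=0$;
\item[(T2)] $U_{e_p}=1$ and $\Phi Z_p=\partial_pU$ for $1\leq p\leq n$;
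\item[(T3)] $\PP\Phi$ is invertible on the span of the $Y_p$, and $[\Phi_{jj}]_0=1$ for $|j|>n$.
\end{itemize}
The torus is \emph{real} if all the coefficients are real and all the $\xi_p$ are positive. The \emph{zero torus} is the torus of order $0$ given by $U=0$, $\Phi=1$, $N=\varpi$.
\end{definition}

For a real torus, $E=0$ means that $\sum_iU^{(i)}e^{\ii ix/L}$, evaluated at $z_{\pm j}=\sqrt{\xi_j}e^{\pm\ii(\theta_j-t\omega_j)}$, solves \eqref{BBM}. The equation $R=0$ means that $\Phi$ reduces the linearised equation to $N$.

We will use several times the following problem: given an odd vector $f$, find an even vector $w$ and $\alpha\in\C^n$ such that
\begin{equation}\label{lin}
(\partial_\omega-N)w+\sum_p\alpha_pZ_p=f,\qquad\PP\Phi w=0 .
\end{equation}
The part $(1-\PP)w$ is given by \eqref{diag}. Then $\PP w$ is determined by the second equation and (T3). Finally, $\alpha$ is determined by $\sum\alpha_pZ_p=\PP f+B\PP w$, whose right-hand side is odd and of weight $0$. If $\Omega$ is Diophantine on $\mathcal M_n$, there is thus a unique solution, with finite norm for any smaller radii.

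\subsection{The twist matrix}\label{subsec:twist}

We need the derivatives of all the frequencies with respect to all the squared amplitudes, including those of the modes that are not excited. Let $(\xi,U,\Phi,N)$ be a torus of order $n$ and let $m\geq n$. We adjoin variables $z_{\pm j}$, $n<j\leq m$, with $\xi_j=0$ and $\omega_j=\Omega_j$. We call $|k|_{>n}$ the \emph{degree} of $z^k$. A product of monomials is either null or has the sum of their degrees. Vectors and their weights are defined as before, and the first identity in \eqref{diag} still holds. By (T1), the operator $\mathcal L=\partial_\omega-\Lambda_U$ satisfies
\[
\mathcal L\Phi=\Phi(\partial_\omega-N)
\]
on vectors.

The monomials of degree at most $1$ have their weight in $\mathcal M_n\cup\{0\}$. Those of degree $2$ have a nonzero weight, and we call $\mathcal S_m$ the set of their weights that are not in $\mathcal M_n$. A monomial with weight in $\mathcal S_m$ has $|\pi(k)|>n$, so $B$ annihilates it. Assume that $\Omega$ is Diophantine on $\mathcal M_n\cup\mathcal S_m$. Set
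\[
\UI=\Phi\sum_{n<|j|\leq m}z_j,\qquad\UII=\mathcal L^{-1}\varpi\big((\UI)^2\big),\qquad\bU=U+\UI+\UII ,
\]
where $\mathcal L$ is inverted on vectors of degree $2$. Then $\partial_\omega\bU=\varpi(\bU+\bU^2)$ modulo terms of degree at least $3$.

\begin{lemma}\label{lem:twist}
For $1\leq j\leq m$, there exist a unique $\alpha\in\C^m$ and a unique even vector $V$ of degree at most $1$, with $V_{e_i}=0$ for all $i\leq m$, such that
\begin{equation}\label{eqtwist}
\partial_\omega V+\partial_\alpha\bU-\varpi(V+2\bU V)=\varpi\,\partial_{\xi_j}(\bU^2)
\end{equation}
modulo terms of degree at least $2$.
\end{lemma}

\begin{proof}
Write $V=\Phi(w_0+w_1)$ and let $f_0+f_1$ be the right-hand side, sorted by degree. By (T2), the equation in degree $0$ is \eqref{lin} with data $\Phi^{-1}f_0$. It determines $w_0$ and $\alpha_1,\dots,\alpha_n$. In degree $1$, the equation reads
\begin{equation}\label{degone}
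(\partial_\omega-N)w_1+\sum_{i>n}\alpha_iZ_i=\Phi^{-1}\Big(f_1+2\varpi(\UI\Phi w_0)-\sum_{p\leq n}\alpha_p\partial_p\UI\Big).
\end{equation}
It is solved as \eqref{lin}. Indeed, the vectors of degree $1$ and weight $0$ are spanned by the $Y_i$ and $Z_i$ with $n<i\leq m$, and $\PP\Phi Y_i=Y_i$ by (T3). In particular, $\alpha_i$ is the coefficient of $z_i$ in the right-hand side of \eqref{degone}.
\end{proof}

\begin{definition}
The \emph{twist matrix} of the torus is defined by $A_{ij}=\alpha_i$. Setting $z_{\pm m}=0$ shows that it does not depend on $m\geq i,j$. We write $A_m=(A_{ij})_{i,j\leq m}$. When this matrix is invertible, we set, for $i>m$,
\[
v_i^{(m)}=\Omega_i-(A_{i1},\dots,A_{im})\,A_m^{-1}(\Omega_1,\dots,\Omega_m)^T ,
\]
with the convention $v^{(0)}=\Omega$.
\end{definition}

\subsection{Good tori and the zero solution}

\begin{definition}
A real torus of order $n$ is \emph{good} if
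\begin{itemize}
\item[(G1)] $\Omega$ is Diophantine on $\mathcal R_{n+1,m}$ for every $m\geq n+1$;
\item[(G2)] every polynomial with integer coefficients in the $\Omega_i$ and the $A_{ij}$ that does not vanish at the zero torus does not vanish at this torus.
\end{itemize}
\end{definition}

Note that (G1) ensures that the twist matrix is defined.

\begin{proposition}\label{prop:origin}
Let $L$ be transcendental. The zero torus is good. Moreover, at every good torus and for all $m\geq0$, the matrix $A_m$ is invertible and the numbers $(v_i^{(m)})_{i>m}$ are rationally independent.
\end{proposition}

The proof relies on the following lemma, which we use again in Section \ref{sec:propag}.

\begin{lemma}\label{lem:compact}
Let $(x_j)_{j\geq p}$ be rationally independent real numbers such that $x_j=\varpi_j+o(j^{-2})$. For all $m\geq p$, there exists $c>0$ such that $|\ell\cdot x|\geq c|\ell|_*$ for all $\ell\in\mathcal R_{p,m}$ supported in $[p,\infty)$.
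\end{lemma}

\begin{proof}
Otherwise, $|\ell\cdot x|/|\ell|_*$ goes to $0$ along some sequence. Since $x_p\neq0$, the coordinate $\ell_p$ remains bounded. After extraction, $\ell=\ell^0+\ell^\infty$, where $\ell^0$ is fixed, $|\ell^\infty|\leq2$ and the support of $\ell^\infty$ goes to infinity. If $\ell^0\neq0$, then $\ell\cdot x\to\ell^0\cdot x\neq0$, which is absurd. If $\ell^0=0$, let $i$ be the smallest index in the support of $\ell$. As $\varpi_j$ is positive and decreasing for large $j$, we have $|\ell\cdot\varpi|\geq\varpi_i-\varpi_{i+1}\sim Li^{-2}$. Since $\ell\cdot(x-\varpi)=o(i^{-2})$ and $|\ell|_*\leq2i^{-2}$, this is absurd too.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:origin}]
We compute the twist of the zero torus. Set $x=i/L$ and $y=j/L$. As in \cite{dS}, we use the identity
\[
\varpi_i+\varpi_j-\varpi_{i+j}=\varpi_i\varpi_j\varpi_{i+j}(3+x^2+xy+y^2).
\]
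With $q(i,j)=[\varpi_i\varpi_j(3+x^2+xy+y^2)]^{-1}$, the coefficient of $z_iz_j$ in $\UII$ is $2q(i,j)$ if $i\neq\pm j$, and that of $z_j^2$ is $q(j,j)$. In Lemma \ref{lem:twist}, we have $w_0=0$, and $A_{ij}$ is $\varpi_i$ times the coefficient of $z_i$ in $2\partial_{\xi_j}(\UI\UII)$. This gives $A_{ij}=4\varpi_i(q(i,j)+q(i,-j))$ for $i\neq j$ and $A_{jj}=2\varpi_jq(j,j)$, that is
\begin{equation}\label{twist0}
A_{ij}=\frac{-8x(1+y^2)}{(3+x^2+y^2)^2-x^2y^2}\quad(i\neq j),\qquad A_{jj}=\frac2{3y}.
\end{equation}
Up to a constant factor, the off-diagonal entries are the kernel $\tilde F$ of \cite{dS}.

Hence $\det A_m$ and $\ell\cdot v^{(m)}$ are rational functions of $L$ with rational coefficients. We show that they are not identically zero by letting $L\to\infty$. First, $A_m/L$ converges to $\operatorname{diag}(2/(3j))$, so $\det A_m\not\equiv0$ and $A_m^{-1}(\varpi_1,\dots,\varpi_m)^T=O(L^{-2})$. Next, $\varpi_i$ and the off-diagonal $A_{ij}$ are odd analytic functions of $x$ near $0$, uniformly for small $y$. We deduce that for $i>m$ and $L$ large,
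\[
v_i^{(m)}=\sum_{r\geq0}\big((-1)^r+O(C^rL^{-2})\big)\Big(\frac iL\Big)^{2r+1},
\]
with coefficients that do not depend on $i$. Let $\ell\neq0$ be supported in $(m,\infty)$. By the Vandermonde determinant, there is a smallest $r$ such that $\sum\ell_ii^{2r+1}\neq0$. Then $L^{2r+1}\ell\cdot v^{(m)}$ has a nonzero limit.

As $L$ is transcendental, $\det A_m$ and $\ell\cdot v^{(m)}$ do not vanish at the zero torus. The case $m=0$ says that the $\varpi_j$ are rationally independent, so Lemma \ref{lem:compact} with $p=1$ gives (G1), while (G2) is trivial. Finally, $\det A_m$ and $(\det A_m)\,\ell\cdot v^{(m)}$ are polynomials with integer coefficients in the $\Omega_i$ and $A_{ij}$. By (G2), they do not vanish at any good torus.
\end{proof}

\section{Adding one mode}\label{sec:newton}

Let $n\geq1$ and let $(\xi^*,U^*,\Phi^*,N^*)$ be a real torus of order $n-1$, with radii $\rho^*$. We see $U^*$, $\Phi^*$ and $N^*$ as objects in $z_{\pm1},\dots,z_{\pm n}$, keeping the same coefficients and completing $b^*$ by zeros. We set $\xi^0=(\xi^*,0)$ and $\omega^0=(\Omega_1^*,\dots,\Omega_n^*)$. We write $\mathcal I^d$ for the vectors or matrices whose monomials all satisfy $|k_n|\geq d$.

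\begin{proposition}\label{prop:newton}
Let $\gamma,\tau>0$ be such that $|\ell\cdot\Omega^*|\geq2\gamma|\kappa|^{-\tau}$ for all $\ell\in\mathcal M_n$. Let $0<\delta<1/10$ be such that $e^{-4\delta}\rho^*$ is admissible. If $r>0$ is small enough, there exist $C^1$ maps $\xi\mapsto(U,\Phi^{\pm1},N)$ on the polydisc $\mathcal B=\{|\xi-\xi^0|_\infty<r^2/8\}\subset\C^n$, for the norms of radii $\rho=e^{-2\delta}(\rho^*,r)$, with real coefficients when $\xi$ is real, such that the following holds.
\begin{itemize}
\item[(a)] The map $\xi\mapsto\big(j^{5/2}(\Omega_j-\varpi_j)\big)_{j\geq1}$ is $C^1$ from $\mathcal B$ to $\ell^\infty$.
\item[(b)] At every point of
\[
\Pi=\{\xi\in\mathcal B\;|\;\forall\ell\in\mathcal M_n,\ |\ell\cdot\Omega(\xi)|\geq2\gamma|\kappa|^{-\tau}\},
\]
the quadruple $(\xi,U,\Phi,N)$ is a torus of order $n$, the differentials of the maps are $\C$-linear, and the differentials of $E$ and $R$ vanish. The inverse in (T3) is uniformly bounded.
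\item[(c)] At $\xi^0$, we have $\Omega=\Omega^*$, $\Phi-\Phi^*\in\mathcal I^1$, $N-N^*\in\mathcal I^1$ and $U-U^*-\Phi^*Y_n\in\mathcal I^2$.
\end{itemize}
\end{proposition}

We correct the torus and its reduction simultaneously, as in \cite{Moser}, on shrinking complex neighbourhoods of the parameter set, as in \cite{P01}. In this section, the constants $C$ do not depend on $r$ or on the step $\nu$.

\subsection{The Newton scheme}

Set
\[
\eta_\nu=r^{\frac12(3/2)^\nu},\quad K_\nu=4^\nu(\ln r)^2,\quad h_0=\frac{r^2}8,\quad h_{\nu+1}=h_\nu K_\nu^{-\tau-2},\quad\rho^\nu=e^{-(2-2^{-\nu})\delta}(\rho^*,r).
\]
Let $\Pi_0=\overline{\mathcal B}$. Given $\Pi_\nu$ and $\Omega^\nu$, let $\Pi_{\nu+1}$ be the set of $\xi\in\Pi_\nu$ such that $|\ell\cdot\Omega^\nu(\xi)|\geq\gamma|\kappa|^{-\tau}$ for all $\ell\in\mathcal M_n$ with $|\kappa|\leq K_\nu$. Let $O_\nu$ be the open $h_\nu$-neighbourhood of $\Pi_\nu$. For $r$ small, the radii $e^{-4\delta}(\rho^*,r)$ are admissible on $O_0$.

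\begin{lemma}\label{lem:iter}
For $r$ small enough, there exist holomorphic maps $(U^\nu,\Phi^\nu,N^\nu)$ on $O_\nu$, with real coefficients for real $\xi$, where $U^\nu$ and $\Phi^\nu$ are even and satisfy (T2) and $N^\nu$ is a normal form, such that
\[
\|E^\nu\|_{\rho^\nu}\leq r\eta_\nu,\qquad\|R^\nu\|_{\rho^\nu}\leq\eta_\nu,
\]
and, on $O_{\nu+1}$ and for the radii $\rho^{\nu+1}$,
\begin{equation}\label{incr}
r^{-1}\|U^{\nu+1}-U^\nu\|+\|\Phi^{\nu+1}-\Phi^\nu\|+\|\Omega^{\nu+1}-\Omega^\nu\|+\|B^{\nu+1}-B^\nu\|\leq K_\nu^C\eta_\nu .
\end{equation}
Moreover $\|\Phi^0-\Phi^*\|\leq Cr$, the point $\xi^0$ belongs to every $\Pi_\nu$, and (c) holds at every step.
\end{lemma}

\begin{proof}
\emph{Initialisation.} For $p<n$, let $Z_p^\dagger$ be the row whose only nonzero entries are $\sgn(j)z_{-j}/(2\xi_p)$ for $j=\pm p$. It satisfies $Z_p^\dagger Z_q=\delta_{pq}$. Set
\[
U^0=U^*+\Phi^*Y_n,\qquad\Phi^0=\Phi^*+\sum_{p<n}(\partial_pU^0-\Phi^*Z_p)Z_p^\dagger,\qquad N^0=N^* .
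\]
Then (T2) holds. Replacing $\xi_p^*$ by $\xi_p$, $p<n$, changes the products by $O(r^2)$. Since $\|Y_n\|\leq2r$ and $(\partial_{\omega^0}-N^*)Y_n=0$, we get
\[
E^0=-\varpi\big((\Phi^*Y_n)^2\big)+O(r^2)=O(r^2),\qquad\Phi^0-\Phi^*=O(r),\qquad R^0=O(r).
\]
We have $\PP\Phi^*Y_n=Y_n$, and $\PP\Phi^*$ preserves the span of $Y_1,\dots,Y_{n-1}$. Its inverse on the span of the $Y_p$ is thus bounded independently of $r$. The sum of the right-hand sides of \eqref{incr} goes to $0$ with $r$. Hence $N^\nu$, $B^\nu$, $(\Phi^\nu)^{\pm1}$ and the inverse of $\PP\Phi^\nu$ remain bounded along the iteration.

We now drop the index $\nu$ and write $+$ for $\nu+1$. By Cauchy's estimate, $\Omega$ varies by at most $Ch_+/h$ on a polydisc of radius $h_+$ centred in $\Pi_+$. Therefore, on $O_+$,
\begin{equation}\label{melnu}
|\ell\cdot\Omega|\geq\frac\gamma2|\kappa|^{-\tau}\qquad\textrm{for }\ell\in\mathcal M_n,\ |\kappa|\leq K .
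\end{equation}
Let $T$ be the projection on the weights with $|\kappa|\leq K$. We use \eqref{loss} a bounded number of times with $\sigma$ a small fixed multiple of $2^{-\nu}$. Each use costs a factor at most $K$. With the same loss of radius, $1-T$ gains a factor $e^{-\sigma(K-2)}\leq\eta$.

\emph{Correction of the torus.} Let $(w,\alpha)$ solve \eqref{lin} with $f=-T\Phi^{-1}E$ and $w=Tw$. By \eqref{melnu}, and since $\|Z_p\|\geq r/C$, we have $\|w\|\leq K^Cr\eta$ and $|\alpha|\leq K^C\eta$. Set $V=\Phi w$, $U_+=U+V$ and $\omega_+=\omega+\alpha$. As $\PP V=0$, we still have $(U_+)_{e_p}=1$. Using $\partial_\alpha U=\Phi\sum\alpha_pZ_p$, we find
\[
E_+=\Phi(1-T)\Phi^{-1}E+Rw+\partial_\alpha V-\varpi(V^2),\qquad\|E_+\|\leq K^Cr\eta^2 .
\]

\emph{Correction of the reduction.} Set $\Phi'=\Phi+DV$, so that $\Phi'Z_p=\partial_pU_+$. Let $N'$ be the normal form obtained from $N$ by replacing $\omega$ with $\omega_+$, and set
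\[
R'=\partial_{\omega_+}\Phi'+\Phi'N'-\Lambda_{U_+}\Phi' .
\]
By \eqref{loss}, we have $\|DV\|+\|R'\|\leq K^C\eta$ and $\|DE_+\|\leq K^C\eta^2$. Since $N'Z_p=\partial_{\omega_+}Z_p$, we have
\[
R'Z_p=(\partial_{\omega_+}-\Lambda_{U_+})\partial_pU_+=\partial_pE_+ .
\]
Hence the odd matrix $Q=(\Phi')^{-1}(R'-DE_+)$ satisfies $QZ_p=0$ for all $p$, and so does each of its parts of given weight.

Let $Q_0$ be the part of weight $0$. It consists of a constant diagonal for $|j|>n$ and of a block $|i|,|j|\leq n$. For $1\leq p,q\leq n$, its entry $(p,-q)$ has the form $\beta_{pq}z_pz_q$, and $Q_0Z_q=0$ gives $(Q_0)_{pq}z_q=\beta_{pq}z_pz_{-q}z_q$. If $\xi_q\neq0$, then $z_q$ is invertible and $(Q_0)_{pq}=\beta_{pq}z_pz_{-q}$. This identity extends to $\xi_q=0$ by continuity. As $Q_0$ is odd, the block has the form of a matrix $B$. Therefore $N_+=N'-Q_0$ is a normal form, and its first $n$ frequencies are $\omega_+$.

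By \eqref{diag} and \eqref{melnu}, there is an even matrix $X$, whose weights are nonzero and satisfy $|\kappa|\leq K$, such that
\[
(\partial_\omega-\ad_N)X=Q_0-TQ,\qquad\|X\|\leq K^C\eta .
\]
Applying this equation to $Z_p$ gives $(\partial_\omega-N)(XZ_p)=0$, whence $XZ_p=0$ by \eqref{diag} and \eqref{melnu}. So $\Phi_+=\Phi'(1+X)$ satisfies (T2). We compute
\[
R_+=DE_++R'X+\Phi'\big((1-T)Q+\partial_\alpha X-\ad_{N'-N}X-XQ_0\big),
\]
which gives $\|R_+\|\leq K^C\eta^2$. For $r$ small, $K_\nu^C\eta_\nu^2\leq\eta_{\nu+1}$ for all $\nu$, and the induction closes. All the operations preserve holomorphy and reality.

\emph{The point $\xi^0$.} When $\xi_n=0$, the $\mathcal I^d$ are ideals. At $\xi^0$, we have $E^0\in\mathcal I^2$, while $R^0$ and $\Phi^0-\Phi^*$ are in $\mathcal I^1$. Assume that $\Omega=\Omega^*$, so that $\xi^0\in\Pi_+$, and that $E\in\mathcal I^2$ and $R\in\mathcal I^1$. Since $\PP$ vanishes on $\mathcal I^2$, we get $\PP w=0$, $\alpha=0$ and $V,E_+\in\mathcal I^2$. Then $DV$, $R'$, $Q$, $X$ and $R_+$ are in $\mathcal I^1$. In particular the constant diagonal of $Q_0$ vanishes for $|j|>n$, so that $\Omega_+=\Omega^*$.
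\end{proof}

\subsection{The high frequencies}

\begin{lemma}\label{lem:asympt}
On $O_\nu$, we have $|\Omega_j^\nu-\varpi_j|\leq C(j^{-3}+\eta_\nu)$ for all $j\geq r^{-1/6}$.
\end{lemma}

\begin{proof}
We drop the index $\nu$, and the $O$'s refer to the radii $e^{-3\delta}(\rho^*,r)$. Let $\phi=\sum_i\Phi_{ij}=1+\psi$, so that $\psi=O(j^{-1})$. The $j$-th column of $R$ gives
\begin{equation}\label{column}
\partial_\omega\psi+\Omega_j\phi=\sum_k\varpi_{j+\pi(k)}\big((1+2U)\phi\big)_kz^k+O(\eta).
\end{equation}
Since $[U]_0=0$, the constant term reads
\begin{equation}\label{constant}
(\Omega_j-\varpi_j)[\phi]_0=2\varpi_j[U\psi]_0+O(\eta).
\end{equation}
Hence $\Omega_j-\varpi_j=O(j^{-2}+\eta)$. As $|\varpi_{j+p}-\varpi_j|\leq C(1+p^2)j^{-2}$, we deduce from \eqref{column} that
\[
\partial_\omega\psi=2\varpi_jU+O(j^{-2}+\eta).
\]
Take $\ell=k+e_i-e_{i+\pi(k)}$ in \eqref{melnu} at the previous step, or in the assumption on $\Omega^*$ if $\nu=0$, and let $i\to\infty$. Together with \eqref{incr}, this gives $|k\cdot\omega|\geq\frac\gamma4|k|^{-\tau}$ for $0<|k|\leq K/4$. Therefore $U=\partial_\omega y+O(\eta)$ for some $y=O(1)$. A series $\partial_\omega f$ has no constant term, so
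\[
[U\psi]_0=-[y\,\partial_\omega\psi]_0+O(\eta)=-2\varpi_j[y\,\partial_\omega y]_0+O(j^{-2}+\eta)=O(j^{-2}+\eta).
\]
We conclude by \eqref{constant}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:newton}]
Set $\tilde\Omega_j^\nu=\Omega_j^\nu$ if $j^3\eta_\nu\leq1$, and $\tilde\Omega_j^\nu=\varpi_j$ otherwise. By Lemma \ref{lem:asympt}, $|\tilde\Omega_j^\nu-\Omega_j^\nu|\leq C\eta_\nu$. We also have
\begin{equation}\label{tilde}
|\tilde\Omega_j^{\nu+1}-\tilde\Omega_j^\nu|\leq K_\nu^C\min\big(\eta_\nu,\ \eta_\nu^{1/6}j^{-5/2}\big).
\end{equation}
This follows from \eqref{incr} if $j^3\eta_\nu\leq1$, and from Lemma \ref{lem:asympt} if $j^3\eta_{\nu+1}\leq1<j^3\eta_\nu$. The difference is null for the other $j$.

Let $\chi_\nu$ be a smooth cut-off with values in $[0,1]$, equal to $1$ near $\Pi_{\nu+1}$, supported in the $(h_{\nu+1}/2)$-neighbourhood of this set, and with $|d\chi_\nu|\leq C/h_{\nu+1}$. Set
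\[
\Omega=\tilde\Omega^0+\sum_\nu\chi_\nu(\tilde\Omega^{\nu+1}-\tilde\Omega^\nu),
\]
and define $U$, $\Phi$ and $b$ in the same way from $U^\nu$, $\Phi^\nu$ and $b^\nu$. For fixed $r$, the quantity $\ln(1/h_\nu)$ grows like $\nu^2$ while $\ln(1/\eta_\nu)$ grows geometrically. By \eqref{incr}, \eqref{tilde} and Cauchy's estimate, the series converge in $C^1$, and (a) holds. The matrix $\Phi$ is close to $\Phi^*$, so that $\Phi$ and $\PP\Phi$ have bounded inverses.

At a point of $\Pi_\nu$, we have $\sup_j|\Omega_j-\Omega_j^\nu|\leq K_\nu^C\eta_\nu$. For $r$ small, it follows by induction that $\Pi\subset\Pi_\nu$ for all $\nu$. At a point of $\Pi$, the maps and their differentials are thus the limits of those of the holomorphic approximations. Cauchy's estimate on a polydisc of radius $h_\nu$ shows that $dE^\nu$ and $dR^\nu$ go to $0$ there. Finally, we divide each column $|j|>n$ of $\Phi$ by $[\Phi_{jj}]_0$. This multiplies $\Phi$ and $R$ on the right by a constant diagonal matrix that commutes with $N$, and it gives (T3). We get (b), and (c) follows from Lemma \ref{lem:iter}.
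\end{proof}

\section{Propagation of the non-degeneracy}\label{sec:propag}

In this section, $L$ is transcendental and the torus $(\xi^*,U^*,\Phi^*,N^*)$ of order $n-1$ is good. We write $A^*$ for its twist matrix.

Let $\ell\in\mathcal M_n$. As $\pi(\ell)=0$, either $\ell'$ has a single index, which is at most $n|\kappa|$, or it has two indices that differ by at most $n|\kappa|$. By (G1), $|\kappa\cdot\omega^0|\geq c|\kappa|^{-C}$, and $\Omega_j^*=O(1/j)$. So either $|\ell'\cdot\Omega^*|\leq|\kappa\cdot\omega^0|/2$, or $\an\ell$ is bounded by a fixed power of $2|\kappa|$. Using (G1) again, we find $\gamma_0>0$ and $\tau_0\geq1$ such that
\begin{equation}\label{mel0}
|\kappa\cdot\omega^0|\geq\gamma_0|\kappa|^{-\tau_0},\qquad|\ell\cdot\Omega^*|\geq\gamma_0|\kappa|^{-\tau_0}\qquad\textrm{for all }\ell\in\mathcal M_n .
\end{equation}
We apply Proposition \ref{prop:newton} with $\gamma=\gamma_0/40$, $\tau=n+4\tau_0+1$ and any allowed $\delta$. From now on $r$ is fixed, and constants may depend on it.

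\begin{proposition}\label{prop:step}
There exist points $\xi\in\Pi$ arbitrarily close to $\xi^0$ at which the torus of order $n$ is good and $\omega(\xi)=\omega^0/(1+\lambda)$, with $\lambda$ real and arbitrarily small.
\end{proposition}

\subsection{A complex line of tori}

\begin{lemma}\label{lem:match}
The twist matrix of the torus of order $n$ at $\xi^0$ is $A^*$. Moreover, $\partial_{\xi_p}\Omega_i(\xi^0)=A_{ip}^*$ for all $p\leq n$ and $i\geq1$.
\end{lemma}

\begin{proof}
We have $\xi^0\in\Pi$, and both twist matrices are defined by (G1). At $\xi^0$, the two constructions of Subsection \ref{subsec:twist} take place in the same algebra. The old degree $|k|_{>n-1}$ is at least the new degree $|k|_{>n}$. By (c), the parts of $\bU$ of old degree $0$ and $1$ are those of $\bU^*$. Its part of old degree $2$ solves the equation that defines the corresponding part of $\bU^*$, so it is equal to it.

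Modulo old degree $2$, the series $\partial_{\xi_j}(\bU^2)$ only involves the terms of $\bU$ of old degree at most $2$. Indeed, for $j<n$ the derivative of the product preserves the degree, and for $j\geq n$ it removes one pair $z_jz_{-j}$, one variable from each factor. Hence a solution of \eqref{eqtwist} for the new torus, once its terms of old degree at least $2$ are removed, is a solution for the old torus. The first claim follows by uniqueness.

For the second claim, note that for all $\xi\in\mathcal B$, modulo new degree $2$,
\[
(\partial_\omega-\varpi)(U+\UI)-\varpi\big((U+\UI)^2\big)=E+R\sum_{n<|j|\leq m}z_j .
\]
By (b), the differential of the right-hand side vanishes at $\xi^0$. So the derivatives of $U+\UI$ and of $(\Omega_1,\dots,\Omega_m)$ with respect to $\xi_p$ solve \eqref{eqtwist} with $j=p$. The normalisation holds by (T2) and (T3).
\end{proof}

By Proposition \ref{prop:origin}, the differential $A_n^*$ of $\xi\mapsto\omega$ at $\xi^0$ is invertible. The inverse function theorem gives a $C^1$ map $\lambda\mapsto\xi(\lambda)$ on a complex disc around $0$, real for real $\lambda$, such that
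\[
\xi(0)=\xi^0,\qquad\omega(\xi(\lambda))=\frac{\omega^0}{1+\lambda}.
\]
We have $\xi'(0)=-(A_n^*)^{-1}\omega^0$. If its last coordinate were null, we would get $v_n^{(n-1)}=0$ at the old torus. Therefore
\begin{equation}\label{open}
\xi_n'(0)\neq0 .
\end{equation}
Set $g(\lambda)=(1+\lambda)\Omega(\xi(\lambda))$ and $g_\ell=\ell\cdot g$, so that $g_\ell=\kappa\cdot\omega^0+g_{\ell'}$. By (a), we have
\begin{equation}\label{gform}
g_j(\lambda)=(1+\lambda)\varpi_j+j^{-5/2}\tilde g_j(\lambda),\qquad\textrm{with $\tilde g$ of class $C^1$ into }\ell^\infty .
\end{equation}
At a point where $\xi(\lambda)\in\Pi$, the maps $\xi$ and $g$ are complex differentiable. By Lemma \ref{lem:match}, $g_j'(0)$ is equal, for $j>n$, to the number $v_j^{(n)}$ of the old torus. These numbers are rationally independent.

\begin{lemma}\label{lem:affine}
Let $\lambda_0$ be a real point such that $\xi(\lambda_0)\in\Pi$ and the $g_j'(\lambda_0)$, $j>n$, are rationally independent. For all $m\geq n+1$, there exist $c>0$ and a disc around $\lambda_0$ on which, for all $\ell\in\mathcal R_{n+1,m}$ with $\ell'\neq0$,
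\begin{equation}\label{affine}
|g_\ell'(\lambda_0)|\geq c|\ell'|_*,\qquad|dg_\ell(\lambda)-g_\ell'(\lambda_0)|\leq\frac14|g_\ell'(\lambda_0)| .
\end{equation}
\end{lemma}

\begin{proof}
The first inequality is Lemma \ref{lem:compact} with $p=n+1$. By \eqref{gform}, the left-hand side of the second one is at most $|\ell'|_*\|d\tilde g(\lambda)-d\tilde g(\lambda_0)\|$.
\end{proof}

\begin{lemma}\label{lem:cone}
Let $f$ be $C^1$ on a disc centred on $\R$ and real on $\R$. Assume that $|df-\mu|\leq|\mu|/2$ for some real $\mu\neq0$. If $\lambda_0$ and $\lambda$ are in the disc, with $\lambda_0$ real and $|\re\lambda-\lambda_0|\leq|\im\lambda|$, then
\[
|\im f(\lambda)|\geq\frac15|\mu|\,|\lambda-\lambda_0|,\qquad|f(\lambda)|\geq\frac19|f(\lambda_0)| .
\]
\end{lemma}

\begin{proof}
We have $|f(\lambda)-f(\lambda_0)-\mu(\lambda-\lambda_0)|\leq\frac12|\mu||\lambda-\lambda_0|$. The first bound follows from $2^{-1/2}-\frac12>\frac15$. Then $|f(\lambda_0)|\leq|f(\lambda)|+\frac32|\mu||\lambda-\lambda_0|\leq9|f(\lambda)|$.
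\end{proof}

Fix $0<s<1/27$ such that \eqref{affine}, with $\lambda_0=0$, holds on the disc $|\lambda|\leq3s$ for all $\ell$ with $0<|\ell'|\leq2$. Set
\begin{align*}
\mathcal E&=\{\lambda\in[-s,s]\;|\;\forall\ell\in\mathcal M_n,\ |g_\ell(\lambda)|\geq20\gamma|\kappa|^{-\tau}\},\\
G&=\{\lambda\in\C\;|\;|\re\lambda|<s,\ \dist(\re\lambda,\mathcal E)<\im\lambda<2s\}.
\end{align*}

\begin{lemma}\label{lem:domain}
The set $\mathcal E$ contains $0$ and has density $1$ at $0$. The set $G$ is open and connected. We have $\xi(\lambda)\in\Pi$ for all $\lambda\in\mathcal E\cup G$, and $\xi$, $U$, $\Phi$, $N$ are holomorphic functions of $\lambda\in G$.
\end{lemma}

\begin{proof}
Let $s'\leq s$. Since $20\gamma=\gamma_0/2$ and $|g_\ell(\lambda)-g_\ell(0)|\leq C|\lambda|$ for $\ell\in\mathcal M_n$, \eqref{mel0} shows that the conditions with $|\kappa|\leq K:=c(s')^{-1/\tau_0}$ hold on $[-s',s']$. The same is true of those with $\ell'=0$. It is also true of those for which $\ell'$ has an index larger than $C|\kappa|^{\tau_0}$, because then $|g_{\ell'}|\leq\frac12\gamma_0|\kappa|^{-\tau_0}$. For each $\kappa$, there remain $O(|\kappa|^{\tau_0})$ conditions. By \eqref{affine}, each of them removes a set of measure $O(|\kappa|^{2\tau_0-\tau})$. The total measure removed from $[-s',s']$ is at most
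\[
C\sum_{|\kappa|>K}|\kappa|^{3\tau_0-\tau}\leq CK^{-\tau_0-1}=o(s').
\]

As $0\in\mathcal E$, every point of $G$ is joined by a vertical segment to the rectangle $\{|\re\lambda|<s<\im\lambda<2s\}\subset G$. So $G$ is connected. For $\lambda\in G$, there is $\lambda_0\in\mathcal E$ with $|\re\lambda-\lambda_0|<\im\lambda$. For $\ell\in\mathcal M_n$, Lemma \ref{lem:cone} gives $|g_\ell(\lambda)|\geq|g_\ell(\lambda_0)|/9$, which is trivial if $\ell'=0$. As $|1+\lambda|\leq10/9$, we get $\xi(\lambda)\in\Pi$. The holomorphy follows from (b).
\end{proof}

\subsection{Boundary uniqueness}

We use the following classical theorem of F.~and M.~Riesz and Privalov, see \cite{Duren}. \emph{A function that is holomorphic in a Jordan domain with rectifiable boundary, continuous on its closure, and null on a subset of the boundary of positive length, is identically zero.} We call \emph{cone at $\lambda_0\in\R$} a set $\{|\re\lambda-\lambda_0|<\im\lambda<h\}$ with $h>0$.

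\begin{lemma}\label{lem:privalov}
Let $\mathcal X\subset\R$ have positive measure. Let $F$ be holomorphic on an open set that contains, for each $\lambda_0\in\mathcal X$, a cone at $\lambda_0$ in which $F$ goes to $0$ as $\lambda\to\lambda_0$. Then $F$ vanishes on a non-empty open set.
\end{lemma}

\begin{proof}
By Egorov's theorem, we may assume that $\mathcal X$ is compact, that the cones have a common height $h$, that the convergence is uniform, and that $\mathcal X$ has diameter less than $h/4$. The theorem above applies to the domain $\{2\dist(\re\lambda,\mathcal X)<\im\lambda<h/2\}$.
\end{proof}

\begin{lemma}\label{lem:G1}
For almost every $\lambda\in\mathcal E$, the $g_j'(\lambda)$, $j>n$, are rationally independent, and $g(\lambda)$ is Diophantine on $\mathcal R_{n+1,m}$ for every $m\geq n+1$.
\end{lemma}

\begin{proof}
If $\ell'\neq0$, the function $g_\ell'$ is holomorphic on $G$, continuous up to $\mathcal E$, and nonzero at $0$. Since $G$ is connected, Lemma \ref{lem:privalov} shows that it vanishes almost nowhere on $\mathcal E$. This is the first claim.

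Fix $m$. Almost all of $\mathcal E$ is then covered by countably many intervals on which \eqref{affine} holds. In such an interval, if $\ell'\neq0$, the set $\{|g_\ell|<\an\ell^{-n-7}\}$ has measure $O(\an\ell^{-n-5})$ and $g_\ell$ has at most one zero. The number of $\ell\in\mathcal R_{n+1,m}$ with $\an\ell\leq M$ is $O(M^{n+4})$, so the Borel-Cantelli lemma applies. If $\ell'=0$, then $g_\ell=\kappa\cdot\omega^0$, which is controlled by (G1) for the old torus.
\end{proof}

\begin{lemma}\label{lem:G2}
Let $\mathcal Q$ be a polynomial with integer coefficients in the $\Omega_i$ and $A_{ij}$ that does not vanish at the zero torus. Let $F(\lambda)$ be its value at the torus $\xi(\lambda)$. Then $F(\lambda)\neq0$ for almost every $\lambda\in\mathcal E$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:match} and (G2) for the old torus, $F(0)\neq0$. Let $m\geq n+1$ be larger than the indices that appear in $\mathcal Q$.

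\emph{Step 1: the form of the twist.} The divisors with weight in $\mathcal S_m$ enter Lemma \ref{lem:twist} only through $\UII$. By \eqref{degone}, $\UII$ contributes to $A_{ij}$ only if $i,j>n$. The contribution is then $\varphi(\UII)$, where $\varphi(f)$ is the coefficient of $z_i$ in $2\Phi^{-1}\varpi\,\partial_{\xi_j}(\UI f)$. The linear form $\varphi$ is bounded for the radii $e^{-\delta}\rho$, while $f^\sharp=\Phi^{-1}\varpi((\UI)^2)$ is bounded for the radii $\rho$. Writing $\ell(k)=k-e_{\pi(k)}$, we get
\begin{equation}\label{borel}
A_{ij}=c_*(\lambda)+\sum_{k}\frac{c_k(\lambda)}{g_{\ell(k)}(\lambda)},\qquad|c_k(\lambda)|\leq Ce^{-\delta|k|},
\end{equation}
where the sum runs over the $k$ of degree $2$ with $\ell(k)\in\mathcal S_m$, and $c_k=(1+\lambda)f_k^\sharp\,\varphi(\Phi z^k)$ if $i,j>n$, $c_k=0$ otherwise. The term $c_*$ only involves divisors with weight in $\mathcal M_n$, which are uniformly controlled on $\Pi$. Hence $c_*$ and the $c_k$ are continuous on $\mathcal E\cup G$ and holomorphic on $G$. Note that $\an{\ell(k)}\leq2m|k|$.

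\emph{Step 2: holomorphy outside some curves.} The normal part of $\ell\in\mathcal S_m$ is $\ell^0-e_l$, where $|\ell^0|=2$ and $\ell^0$ belongs to a finite set. The function $g_{\ell^0}$ satisfies \eqref{affine} on $|\lambda|\leq3s$, and $dg_l$ goes to $0$ uniformly as $|l|\to\infty$. So, unless $\ell'$ belongs to a finite set $\mathcal F$ of such normal parts, Lemma \ref{lem:cone} applies to $g_\ell$ on the whole disc with $\mu=g_{\ell^0}'(0)$. It gives
\begin{equation}\label{nonreal}
|\im g_\ell(\lambda)|\geq c\im\lambda\qquad\textrm{on }G .
\end{equation}
For $\ell'\in\mathcal F$, the function $g_{\ell'}$ is holomorphic on $G$, and it is not constant since $g_{\ell'}'(0)\neq0$. Let $\Gamma$ be the set of points of $G$ at which one of these finitely many functions is real. On $G\setminus\Gamma$, all the divisors in \eqref{borel} are locally bounded from below. Hence $F$ is defined and holomorphic on $G\setminus\Gamma$.

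\emph{Step 3: limits at the real axis.} Let $\lambda_0$ be either $0$ or a point of $\mathcal E\cap(-s,s)$ at which Lemma \ref{lem:G1} holds. Then $g(\lambda_0)$ is Diophantine on $\mathcal S_m$. By Lemmas \ref{lem:affine} and \ref{lem:cone}, some cone at $\lambda_0$ is contained in $G\setminus\Gamma$, and $|g_\ell(\lambda)|\geq|g_\ell(\lambda_0)|/9$ in this cone for all $\ell\in\mathcal S_m$. By dominated convergence in \eqref{borel}, $F(\lambda)\to F(\lambda_0)$ in the cone.

\emph{Step 4: crossing the curves.} We claim that if $F$ vanishes on a non-empty open subset of $G\setminus\Gamma$, then it vanishes on $G\setminus\Gamma$. Let $\Sigma\subset G$ consist of the critical points of the $g_{\ell'}$, $\ell'\in\mathcal F$, and of the isolated points of the intersections of two sets $\{\im g_{\ell'}=0\}$. These sets are locally finite unions of analytic arcs, so $\Sigma$ is closed and discrete in $G$, and $G\setminus\Sigma$ is connected.

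Near a point of $\Gamma\setminus\Sigma$, the set $\Gamma$ is a single analytic arc. Each $g_{\ell'}$, $\ell'\in\mathcal F$, is either bounded away from $\R$ there, or real on the arc with a nonzero derivative. Take a function of the second kind as a local coordinate, so that the arc becomes a real interval. For almost every point $\lambda_1$ of the arc, all the functions of the second kind satisfy
\[
|\kappa\cdot\omega^0+g_{\ell'}(\lambda_1)|\geq c(1+|\kappa|)^{-n-1}\qquad\textrm{for all }\kappa\in\Z^n ,
\]
with $c>0$ depending on $\lambda_1$. By Lemma \ref{lem:cone}, these bounds persist, up to a factor $9$, in small cones at $\lambda_1$ on both sides of the arc. The other divisors are bounded from below, by \eqref{nonreal} when $\ell'\notin\mathcal F$. By \eqref{borel}, $F$ has the same limit in the two cones. If $F$ vanishes on one side of the arc, Lemma \ref{lem:privalov} thus shows that it vanishes on the other side.

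It follows that the set of points of $G\setminus\Sigma$ near which $F=0$ outside $\Gamma$ is open and closed in $G\setminus\Sigma$. This proves the claim.

\emph{Conclusion.} Assume that $F$ vanishes on a subset of $\mathcal E$ of positive measure. By Step 3 and Lemma \ref{lem:privalov}, it vanishes on a non-empty open set, hence on $G\setminus\Gamma$ by Step 4. Step 3 at $\lambda_0=0$ then gives $F(0)=0$, which is absurd.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
There are countably many polynomials with integer coefficients. By Lemmas \ref{lem:G1} and \ref{lem:G2}, the torus $\xi(\lambda)$ satisfies (G1) and (G2) for almost every $\lambda\in\mathcal E$. By \eqref{open}, it is real for small $\lambda\in\mathcal E$ of the appropriate sign. As $\mathcal E$ has density $1$ at $0$, such $\lambda$ exist arbitrarily close to $0$.
\end{proof}

\section{Proof of the result}\label{sec:proof}

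Given a real torus, we substitute $z_{\pm j}=\sqrt{\xi_j}e^{\pm\ii\theta_j}$ in $U$, $\Phi$ and $B$, which become Fourier series in $\theta$. We measure them with the norms of Section \ref{sec:tori} for the radii $e^{aj}\sqrt{\xi_j}$. In terms of Fourier coefficients, this amounts to using the weight $e^{a\an k}$. These norms, which we write $\|\cdot\|_a$, do not depend on the order of the torus. A matrix $M$ then defines an operator $M(\theta)$ on the spatial Fourier coefficients. Since $|\varpi_j/\varpi_{j+p}|\leq C(1+|p|)$, its norm on the complexification of $H$ is at most $C\|M\|_a$, where $C$ depends only on $L$ and $a$.

\begin{proof}[Proof of Theorem \ref{th:main}]
We may assume that $\varepsilon$ is small. We build by induction good tori $(\xi^{(n)},U_n,\Phi_n,N_n)$ of order $n$, with radii such that $\rho_j>e^{aj}(\xi_j^{(n)})^{1/2}$. We start from the zero torus, which is good by Proposition \ref{prop:origin}. At each step, we choose $\delta$ so small that $e^{-4\delta}\rho^*$ still satisfies these inequalities, and we apply Proposition \ref{prop:step}. The new radii satisfy them when $\lambda$ is small.

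As $\lambda\to0$, we have $\xi\to\xi^0$, and the terms that contain $z_{\pm n}$ go to $0$ for $\|\cdot\|_a$. By continuity and (c), the new torus converges to the old one for these norms. We can thus choose $\lambda=\lambda_n$ such that
\[
|\lambda_n|+\|U_n-U_{n-1}\|_a+\|\Phi_n-\Phi_{n-1}\|_a+\|B_n-B_{n-1}\|_a+\sup_jj|\Omega_j^{(n)}-\Omega_j^{(n-1)}|\leq2^{-n}\varepsilon
\]
and $\xi_j^{(n)}>\xi_j^{(j)}/2$ for all $j\leq n$. Let $(\hat u_k)$, $\Phi$ and $\omega$ be the limits of the Fourier coefficients of $U_n$, of $\Phi_n$ and of $\Omega^{(n)}$. The bounds on $\hat u$ and $\omega$ follow, and by (T2), $\hat u_{e_j}=\lim_n(\xi_j^{(n)})^{1/2}>0$.

The equations $E=0$ pass to the limit and give
\[
(k\cdot\omega)\hat u_k=\varpi_{\pi(k)}(\hat u+\hat u*\hat u)_k\qquad\textrm{for all }k\in\mathcal Z,
\]
which is item 1.

The vector $(\omega_1,\dots,\omega_n)$ is the product of $(\Omega_1^{(n)},\dots,\Omega_n^{(n)})$ by the nonzero number $\prod_{m>n}(1+\lambda_m)^{-1}$. By (G1), the $\omega_j$ are therefore rationally independent. The map $\mathcal U$ is continuous on a compact set, so it remains to check that it is injective. Assume that $\mathcal U(\theta)=\mathcal U(\theta')$. Equation \eqref{BBM} is an ordinary differential equation in the algebra of absolutely convergent Fourier series, so $\mathcal U(\theta-t\omega)=\mathcal U(\theta'-t\omega)$ for all $t$. The time averages against $e^{\ii t\omega_j}$ give $\hat u_{e_j}e^{\ii\theta_j}=\hat u_{e_j}e^{\ii\theta_j'}$ for all $j$. This proves item 2.

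We turn to item 4. For $\varepsilon$ small, we have $\|\Phi_n(\theta)-1\|\leq1/10$ and $\|B_n(\theta)\|\leq1$ as operators, for all $n$ and $\theta$. We use $R=0$, $B_n^2=0$ and
\[
B_n(\theta-t\omega^{(n)})=e^{-\ii t\Omega^{(n)}}B_n(\theta)e^{\ii t\Omega^{(n)}} .
\]
They show that the flow of the linearised equation $\partial_tv+W((1+2u)v)=0$ along the $n$-th torus is
\[
\Phi_n(\theta-t\omega^{(n)})\,e^{-\ii t\Omega^{(n)}}\big(1-\ii tB_n(\theta)\big)\Phi_n(\theta)^{-1}.
\]
Its norm is at most $2(1+|t|)$. The generators of these flows are bounded on $H$ and converge in norm, locally uniformly in time. The bound therefore passes to the limit.

Finally, we prove item 3. The linearised flow preserves $\mathcal W$, and $\partial_{\theta_j}\mathcal U(\theta-t\omega)$ solves the linearised equation. Hence the continuous function $\mathcal W(\partial_{\theta_i}\mathcal U,\partial_{\theta_j}\mathcal U)$ is constant along the orbits, which are dense, so it is constant. Integrating by parts twice shows that its average over $\theta$ is symmetric in $(i,j)$. As it is also skew-symmetric, it vanishes. The closed span $\mathcal T$ of the $\partial_{\theta_j}\mathcal U(\theta)$ is thus isotropic.

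Let $H_s$ and $H_c$ be the closed spans of the functions $\sin(\theta_j+jx/L)$ and $\cos(\theta_j+jx/L)$, so that $H=H_s\oplus H_c$. The matrix $\Phi$ is even with real coefficients, so $\Phi(\theta)$ acts on $H$. In the limit, (T2) gives
\[
\partial_{\theta_j}\mathcal U(\theta)=-2\hat u_{e_j}\,\Phi(\theta)\sin(\theta_j+jx/L).
\]
Since no $\hat u_{e_j}$ vanishes and $\|\Phi(\theta)-1\|\leq1/10$, we get $\mathcal T=\Phi(\theta)H_s$. Let $J$ be the Fourier multiplier by $\ii\sgn(j)$. It is an isometry that maps $H_c$ to $H_s$, and $\mathcal W(v,Jv)=\|v\|_H^2$. If $\Phi(\theta)(v_s+v_c)$ is orthogonal to $\mathcal T$ for $\mathcal W$, then by isotropy
\[
0=\mathcal W\big(\Phi(\theta)v_c,\Phi(\theta)Jv_c\big)\geq\frac12\|v_c\|_H^2 .
\]
Hence $v_c=0$, and $\mathcal T$ is Lagrangian.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBM} T.~B. Benjamin, J.~L. Bona and J.~J. Mahony. Model equations for long waves in nonlinear dispersive systems. \emph{Philos. Trans. Roy. Soc. London Ser. A} 272 (1972).

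\bibitem{BGR} J. Bernier, B. Gr\'ebert and T. Robert. Infinite dimensional invariant tori for nonlinear Schr\"odinger equations. arXiv:2412.11845.

\bibitem{BP} J. Bernier and M. Procesi. Lagrangian invariant tori for completely resonant nonlinear Schr\"odinger equations. arXiv:2610.26044.

\bibitem{BB} M. Berti and L. Biasco. Branching of Cantor manifolds of elliptic tori and applications to PDEs. \emph{Comm. Math. Phys.} 305 (2011).

\bibitem{B96} J. Bourgain. Construction of approximative and almost periodic solutions of perturbed linear Schr\"odinger and wave equations. \emph{Geom. Funct. Anal.} 6 (1996).

\bibitem{B05} J. Bourgain. On invariant tori of full dimension for 1D periodic NLS. \emph{J. Funct. Anal.} 229 (2005).

\bibitem{CMS} C. Carminati, S. Marmi and D. Sauzin. There is only one KAM curve. \emph{Nonlinearity} 27 (2014). arXiv:1104.2979.

\bibitem{dS} A.-S. de Suzzoni. Discrete wave turbulence for the Benjamin-Bona-Mahony equation, Part I: oscillations for the correlations between the solutions and its initial datum. arXiv:2306.05249.

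\bibitem{Duren} P.~L. Duren. \emph{Theory of $H^p$ spaces}. Academic Press, 1970.

\bibitem{Eliasson} L.~H. Eliasson. Perturbations of stable invariant tori for Hamiltonian systems. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 15 (1988).

\bibitem{Huang} G. Huang. Infinite-dimensional invariant tori for generalized Benjamin--Ono equations on the circle. arXiv:2612.03140.

\bibitem{Kuksin} S.~B. Kuksin. Hamiltonian perturbations of infinite-dimensional linear systems with an imaginary spectrum. \emph{Funct. Anal. Appl.} 21 (1987).

\bibitem{KP} S.~B. Kuksin and J. P\"oschel. Invariant Cantor manifolds of quasi-periodic oscillations for a nonlinear Schr\"odinger equation. \emph{Ann. of Math.} 143 (1996).

\bibitem{Moser} J. Moser. Convergent series expansions for quasi-periodic motions. \emph{Math. Ann.} 169 (1967).

\bibitem{Olver} P.~J. Olver. Euler operators and conservation laws of the BBM equation. \emph{Math. Proc. Cambridge Philos. Soc.} 85 (1979).

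\bibitem{P01} J. P\"oschel. A lecture on the classical KAM theorem. \emph{Proc. Sympos. Pure Math.} 69 (2001).

\bibitem{P02} J. P\"oschel. On the construction of almost periodic solutions for a nonlinear Schr\"odinger equation. \emph{Ergodic Theory Dynam. Systems} 22 (2002).

\bibitem{SY} G. Shi and D. Yan. KAM tori for the generalized Benjamin-Bona-Mahony equation. arXiv:1911.08104.

\bibitem{Wayne} C.~E. Wayne. Periodic and quasi-periodic solutions of nonlinear wave equations via KAM theory. \emph{Comm. Math. Phys.} 127 (1990).

\bibitem{WY} Y. Wu and X. Yuan. Infinite-dimensional invariant tori for the perturbed modified KdV equation. arXiv:2611.24652.

\bibitem{Yuan} X. Yuan. KAM theorem with normal frequencies of finite limit-points for some shallow water equations. \emph{Comm. Pure Appl. Math.} 74 (2021). arXiv:1809.05671.

\end{thebibliography}

\end{document}
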